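\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem*{prob}{Reduced Problem}
\theoremstyle{remark}
\newtheorem{ex}{Example}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\X}{\mathbb X}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\p}{\varphi}
\newcommand{\pt}{\widetilde\varphi}
\newcommand{\Gt}{\widetilde G}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rm}{\operatorname{Rm}}
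\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\step}[1]{\vspace{1em}\noindent{\bf Step #1.}}

\title[Ricci-Flat Manifolds]{Ricci-Flat Manifolds with Quadratic Curvature
Decay and Infinite Topological Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $n$-dimensional metrics with $n-2$ commuting symmetries, the equation
$\Ric=0$ reduces to a harmonic map into $SL(n-2,\R)/SO(n-2)$ with prescribed
singularities along an axis in $\R^3$. We use such maps to construct, in
every dimension $n\geq5$, complete simply connected Ricci-flat manifolds
whose curvature decays quadratically and whose second Betti number is
infinite. Each of them has a circle of distinct asymptotic cones, none of
which is a metric cone. The exponent of volume growth can be any number
strictly between $3$ and $4$, and in particular the curvature is square
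integrable.
\end{abstract}

\maketitle

\section{Introduction}

An axially symmetric harmonic map $\p\colon\R^3\sm\A\to SL(k,\R)/SO(k)$,
where $\A$ is the $z$-axis, determines a Ricci-flat metric in dimension
$n=k+2$ which is invariant under the torus $\T^k$. The singularities of $\p$
divide $\A$ into intervals, called rods, over each of which one circle of the
torus shrinks to a point. The rods determine the topology of the manifold,
and the metric is smooth provided that the cone angle along every rod is
$2\pi$.

We apply this reduction to the following problem. Let $(M,g)$ be a complete
Ricci-flat manifold with {\em quadratic curvature decay}:
\begin{equation}\label{eq:decay}
  |\Rm|\leq C(1+r)^{-2},
\end{equation}
where $r$ is the distance to a fixed point. Must $M$ have finite topological
type? Must it have a unique asymptotic cone, that is, a unique pointed
Gromov--Hausdorff limit of $(M,R^{-2}g)$ as $R\to\infty$?

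The rate in~\eqref{eq:decay} is the critical one. Decay of order
$r^{-2-\delta}$ forces finite topological type by Abresch~\cite{abresch},
whereas without an assumption on the Ricci curvature~\eqref{eq:decay} does
not restrict the topology of an open manifold, see~\cite{lott:shen}. For
Ricci-flat metrics satisfying~\eqref{eq:decay}, the asymptotic cone is known
to be a unique metric cone in two cases: when the volume growth is Euclidean,
by Colding and Minicozzi~\cite{colding:minicozzi}, and when $n=4$, by the
recent preprint~\cite{structure}. In both cases the critical point theory of
$r$ then gives finite topological type.

The finiteness question goes back to Sha and Shen~\cite{sha:shen}, who raised
it for $\Ric\geq0$ and sectional curvature at least $-Cr^{-2}$. Jiang and
Yang~\cite{jiang:yang1,jiang:yang2} found counterexamples in that class for
$n\geq5$, but these have positive Ricci curvature. Ricci-flat manifolds of
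infinite topological type were found by Anderson, Kronheimer and
LeBrun~\cite{akl}, and by Khuri, Reiris, Weinstein and Yamada~\cite{krwy}.
Among the former, Hattori found examples with any volume growth exponent in
$(3,4)$, and examples with more than one asymptotic
cone~\cite{hattori1,hattori2}. None of these Ricci-flat examples
satisfies~\eqref{eq:decay}, and as far as we know both questions have
remained open for every $n\geq5$.

In this paper, we show that both have a negative answer in every dimension
$n\geq5$. The precise statement is the Main Theorem in
Section~\ref{sec:results}. The method is that of Weinstein~\cite{weinstein}:
if a map into a nonpositively curved space is approximately harmonic, then
there is a harmonic map whose distance from it is at most the Newtonian
potential of its tension. We start from an explicit solution whose rods form
a geometric progression. It would be smooth if certain real vectors, one for
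each rod, belonged to a lattice. These vectors grow exponentially, so that
rounding them to integer vectors creates a tension which is summable over all
scales. Weinstein's estimate then controls all the cone angles at once, and we
correct them by moving the endpoints of the rods.

Weinstein's method was carried over to targets of higher rank
in~\cite{kwy}, and to Riemannian four-manifolds by Kunduri and
Lucietti~\cite{kunduri:lucietti}. The idea of removing the cone angles of a
non-explicit harmonic map by a topological argument in the rod lengths is
taken from Li and Sun~\cite{li:sun}, who used it for finitely many rods and
$n=4$. Our proof of regularity at the axis uses the relation with the
self-dual Yang--Mills equations found by L.~Witten and
Ward~\cite{witten,ward}.

The rounding is possible only for $k\geq3$. When $k=2$, the vectors of two
adjacent rods have to form a basis of $\Z^2$, and so they cannot be long and
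nearly orthogonal. We also note that the construction gives no information
about K\"ahler metrics, or about volume growth faster than $r^4$.

Section~\ref{sec:prelim} contains the reduction, the regularity theory, and
the explicit solutions. The Main Theorem is stated and proved in
Section~\ref{sec:results}.

\section{Set-Up and Preliminaries}\label{sec:prelim}

Fix $n\geq5$ and put $k=n-2$. We identify axially symmetric functions on
$\R^3\sm\A$ with functions of $y=(\rho,z)$ in the half-plane
$\Pi=\{\rho>0\}$, and we write $\check y=(\rho,-z)$. On $\Pi\times\R^k$,
consider the metric
\begin{equation}\label{eq:metric}
  g=e^{2\nu}(d\rho^2+dz^2)+\sum_{b,c=1}^kG_{bc}\,d\theta^b d\theta^c,
\end{equation}
where $\nu$ and the positive definite matrix $G$ depend only on $y$, and
$\det G=\rho^2$. Let $J=G^{-1}dG$. The metric $g$ is Ricci-flat if
\begin{gather}
  \D_\rho(\rho J_\rho)+\D_z(\rho J_z)=0, \label{eq:harmonic}\\
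  \nu_\rho=-\frac1{2\rho}+\frac\rho8\tr(J_\rho^2-J_z^2),\qquad
  \nu_z=\frac\rho4\tr(J_\rho J_z), \label{eq:nu}
\end{gather}
see~\cite{harmark}, where the computation does not depend on the signature.
When~\eqref{eq:harmonic} holds, we call $G$ a {\em solution}, and
then~\eqref{eq:nu} determines $\nu$ up to a constant. These equations are
unaffected by a dilation of $y$ or by a change of basis in $\R^k$; such
changes multiply $\det G/\rho^2$ by a harmless constant.

Let $\X=SL(k,\R)/SO(k)$ be the space of positive definite matrices of
determinant one, with the metric $\tr(\p^{-1}d\p)^2$. It is complete, simply
connected and nonpositively curved. The tension of the map
$\p=\rho^{-2/k}G\colon\R^3\sm\A\to\X$ satisfies
$|\tau(\p)|^2=\tr(\operatorname{div}J)^2$, so $G$ is a solution exactly when
$\p$ is harmonic. For two such maps,
\begin{equation}\label{eq:compare}
  \dist(\p,\p')\leq d\quad\text{implies}\quad e^{-d}G'\leq G\leq e^dG'.
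\end{equation}
If $\omega=r_1+ir_2$ is any conformal coordinate, and
$e^{2\nu}(d\rho^2+dz^2)=e^{2\mu}|d\omega|^2$, then for a solution we have:
\begin{equation}\label{eq:mu}
\begin{aligned}
  2\,\D_\omega\mu\;\D_\omega\log\rho
   &=\D_\omega^2\log\rho+\tfrac14\tr J_\omega^2,\\
  (\D_1^2+\D_2^2)\mu&=\tfrac12|d\log\rho|^2-\tfrac18\tr(J_1^2+J_2^2).
\end{aligned}
\end{equation}
Indeed, both identities are conformally covariant, and for $\omega=\rho+iz$
they are~\eqref{eq:nu} and its divergence.

\begin{defn}
A {\em rod structure} is a division of $\A$ into consecutive bounded
intervals $I_j$, $j\in\Z$, together with vectors $v_j\in\R^k$ such that
$v_{j-1}$ and $v_j$ are independent. The endpoints of the rods $I_j$ are
called {\em corners}. The rod structure is {\em admissible} if the $v_j$ lie
in $\Z^k$ and span $\R^k$, and each pair $v_{j-1},v_j$ is part of a basis of
$\Z^k$.
\end{defn}

We use three types of charts on $\overline\Pi$. A chart of type $m=0$ is a
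disk with closure in $\Pi$, and a chart of type $m=1$ is a half-disk whose
closed diameter lies in the interior of a rod. In both cases we put
$(r_1,r_2)=(\rho,z)$. A chart of type $m=2$ is a half-disk centered at a
corner $y_*=(0,z_*)$ whose closure contains no other corner. There we use the
conformal coordinates $r_1,r_2\geq0$ given by:
\[
  r_1^2=|y-y_*|-(z-z_*),\qquad r_2^2=|y-y_*|+(z-z_*),\qquad \rho=r_1r_2 .
\]
A basis of $\R^k$ is {\em adapted} to a chart if, for each $b\leq m$, its
$b$-th element is a multiple of the vector of the rod $\{r_b=0\}$. We put
$D=\diag(r_1^2,\dots,r_m^2,1,\dots,1)$.

\begin{defn}
We say that $G$ is {\em $C$-bounded} in a chart, with respect to an adapted
basis, if its matrix in that basis satisfies $C^{-1}D\leq G\leq CD$. We say
that $G$ {\em has} the given rod structure if $\overline\Pi$ is covered by
charts in each of which $G$ is $C$-bounded for some $C$.
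\end{defn}

Below, {\em even} means even in each of $r_1,\dots,r_m$. Recall that a smooth
even function is a smooth function of the squares of these variables, with
corresponding bounds on derivatives.

\begin{lemma}\label{lemma:reg}
Let $G$ be a solution which is $C$-bounded in a chart. Then $F=D^{-1}G$,
$F^{-1}$ and $\mu$ extend to smooth even functions. On the concentric chart
of half the radius, $F$, $F^{-1}$, $d\mu$ and all their derivatives are
bounded in terms of $C$ and the chart. For $b\leq m$, the function
$e^{2\mu}/F_{bb}$ is constant along $\{r_b=0\}$.
\end{lemma}

\begin{proof}
Put $\zeta_1=r_1e^{i\phi_1}$. Put $\zeta_2=r_2e^{i\phi_2}$ if $m=2$, and
$\zeta_2=r_2+i\phi_2$ otherwise. We regard $G$ as a function of
$\zeta\in\C^2$ independent of $\phi_1,\phi_2$. Since~\eqref{eq:harmonic} is
conformally invariant, it takes the form
$\sum_b\D_{\bar\zeta_b}(G^{-1}\D_{\zeta_b}G)=0$. Let
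$P=\diag(\zeta_1,\dots,\zeta_m,1,\dots,1)$, and define a Hermitian matrix $H$
by $G=P^*HP$. As $P$ is holomorphic, we have for any $G$:
\begin{equation}\label{eq:gauge}
  \sum_b\D_{\bar\zeta_b}(G^{-1}\D_{\zeta_b}G)
  =P^{-1}\Bigl(\sum_b\D_{\bar\zeta_b}(H^{-1}\D_{\zeta_b}H)\Bigr)P .
\end{equation}
Thus $H$ satisfies the same equation off the set $\{\det P=0\}$, and
$C^{-1}\leq H\leq C$. The equation gives $\Delta\tr H\geq c|\nabla H|^2$,
and hence $\int\chi^2|\nabla H|^2\leq C'\int|\nabla\chi|^2$ for every
cut-off function $\chi$ supported off that set. The set has real codimension
two, and so zero capacity. It follows that $H\in W^{1,2}_{\rm loc}$, and that
the equation holds weakly across the set.

By Bando and Siu~\cite[Proposition~1]{bando:siu}, a positive Hermitian
$W^{1,2}$ weak solution of this equation, with $H$ and $H^{-1}$ bounded, is of
class $C^{1,\gamma}$, with interior estimates depending only on these bounds
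and on the domain. Schauder theory then bounds all derivatives of $H$.
Restrict $H$ to real $\zeta$. For $b\leq m$ and $c\neq b$, the entry $H_{bc}$
is odd in $r_b$, hence divisible by $r_b$. Therefore $F=P^{-1}HP$ is smooth
and even, and so is $F^{-1}$, because $\det F=\det H$.

Let $E_b$ be the projection on the $b$-th coordinate, and let
$K_b=(\D_bF)F^{-1}$. Then $FJ_bF^{-1}=2E_b/r_b+K_b$ for $b\leq m$, where $K_b$
is odd in $r_b$, while $FJ_bF^{-1}=K_b$ for $b>m$. In particular,
$\tr J_b^2-4/r_b^2$ is smooth and even for $b\leq m$.

If $m\leq1$, it now follows from~\eqref{eq:nu} that $\mu=\nu$ is smooth and
even, with the stated bounds. If $m=1$, then on $\{\rho=0\}$ we have
$\nu_z=\frac12(K_2)_{11}$. The symmetry of $G$ gives $F_{c1}=0$ there for
$c\neq1$, so $(K_2)_{11}=\D_z\log F_{11}$, and $e^{2\nu}/F_{11}$ is constant.

If $m=2$, the previous case applies away from the corner. The terms
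$r_b^{-2}$ cancel in both equations~\eqref{eq:mu}, and
$\tr J_1J_2=O(r_1/r_2+r_2/r_1)$. Since
$|\D_\omega\log\rho|=|\omega|/(2r_1r_2)$, the first equation gives
$d\mu=O(|\omega|)$. The right side of the second is smooth and even. Hence
the singularity of $\mu$ at $\omega=0$ is removable, and the bounds follow
from those for the Poisson equation.
\end{proof}

Let $G$ be a solution with a given rod structure, and write
$|v|_G^2=v^tGv$. By Lemma~\ref{lemma:reg}, the limit
\[
  \ell_j=\lim_{\rho\to0}\frac{\rho\,e^\nu}{|v_j|_G}
\]
is a positive constant on $I_j$. In a chart where $I_j=\{r_b=0\}$, it is also
the limit of $r_be^\mu/|v_j|_G$. We define the {\em defect} at the corner
$y_*$ between $I_{j-1}$ and $I_j$ to be
\begin{equation}\label{eq:defect}
  \log\frac{\ell_{j-1}}{\ell_j}
  =\lim_{y\to y_*}\log\frac{r_2\,|v_j|_G}{r_1\,|v_{j-1}|_G}.
\end{equation}
The right side involves neither $\nu$ nor any derivative of $G$. This is why
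an estimate for the distance in $\X$ will be enough to control it.

\begin{prob}
Find an admissible rod structure, and a solution $G$ with that rod structure,
for which all the defects vanish.
\end{prob}

Given a solution of the Reduced Problem, we choose the constant in $\nu$ so
that $\ell_j=1$ for all $j$. Let $\Gamma\subset\Z^k$ be the lattice generated
by the $v_j$, and let $\T^k=\R^k/2\pi\Gamma$. Let $M$ be obtained from
$\overline\Pi\times\T^k$ by dividing the fiber over each point of $\A$ by the
circles generated by those $v_j$ for which $\overline I_j$ contains the point.

\begin{thm}\label{thm:manifold}
The metric~\eqref{eq:metric} extends to a smooth Ricci-flat metric on the
$n$-manifold $M$. Moreover, $M$ is simply connected and $b_2(M)=\infty$.
\end{thm}

\begin{proof}
Each pair $v_{j-1},v_j$ is part of a basis of $\Gamma$. Over a chart, take a
basis of $\Gamma$ whose first $m$ elements are the rod vectors. Then $M$ is
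identified with an open subset of $\C^m\times\R^{2-m}\times\T^{k-m}$, with
$(r_b,\theta^b)$, $b\leq m$, as polar coordinates. For $b\leq m$, we have
\[
  e^{2\mu}dr_b^2+G_{bb}(d\theta^b)^2
  =F_{bb}\bigl(dr_b^2+r_b^2(d\theta^b)^2\bigr)
  +\frac{e^{2\mu}-F_{bb}}{r_b^2}\,(r_b\,dr_b)^2,
\]
and the last coefficient is smooth and even because $\ell_j=1$. The entry
$G_{bc}$ is divisible by $r_b^2$, and when $m=2$ the entry
$G_{12}=r_1^2F_{12}=r_2^2F_{21}$ is divisible by $r_1^2r_2^2$. Since
$r_b\,dr_b$ and $r_b^2\,d\theta^b$ are smooth forms, $g$ is smooth. It is
positive definite because $G\geq C^{-1}D$, and Ricci-flat by continuity.

The preimage $Z_j$ of $\overline I_j$ is a compact cooriented submanifold of
codimension two, and the complement of the $Z_j$ is $\Pi\times\T^k$. Hence
$\Gamma=\pi_1(\T^k)$ maps onto $\pi_1(M)$. The loop $v_j$ bounds a small disk
which meets $Z_j$ transversally once, and meets no other $Z_i$. Thus
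$\pi_1(M)=0$. Furthermore, an integer relation $\sum m_jv_j=0$ allows us to
close up the corresponding sum of disks in $\Pi\times\T^k$. This gives a
$2$-cycle whose intersection number with $Z_j$ is $m_j$. Any $k+1$ of the
$v_j$ satisfy a nontrivial relation, and disjoint sets of indices give
independent homology classes.
\end{proof}

We turn to the explicit solutions, which belong to the generalized Weyl class
of Emparan and Reall~\cite{emparan:reall}.

\begin{ex}\label{ex:weyl}
Let $e_1,\dots,e_k$ be the standard basis, and let $\sigma$ be the linear map
which exchanges $e_1$ and $e_2$ and fixes the other $e_b$. Put $a_j=e_1$ for
odd $j>0$, let $a_0,a_2,a_4,\dots$ run cyclically through $e_3,\dots,e_k$
starting with $e_3$, and put $a_{-j}=\sigma a_j$. For $j\geq1$, let
\[
  \e_j=a_j-a_{j-1},\qquad
  d_j=\tfrac12(1+a_j\cdot\sigma a_j)=
  \begin{cases}1/2,&j\text{ odd},\\ 1,&j\text{ even}.\end{cases}
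\]
Given $A,B\geq10$, define $\bar z_1=1$, $\bar z_{j+1}=e^A\bar z_j$ for odd
$j$, and $\bar z_{j+1}=e^B\bar z_j$ for even $j$. Let
\[
  \K=\bigl\{x=(x_j)_{j\geq1}:\ |x_j|\leq10^{-j}\bigr\},
\]
a compact convex subset of $\ell^\infty$. For $x\in\K$, put
$z_j=e^{x_j}\bar z_j$, and take the rods $I_0=(-z_1,z_1)$,
$I_j=(z_j,z_{j+1})$ and $I_{-j}=-I_j$. Note that
$z_i/z_j\leq10^{-4(j-i)}$ for $i<j$. Consider the harmonic functions
\begin{align*}
  q(y)&=\frac12\int_0^1\frac{dt}{|y-(0,t)|},\\
  p(y)&=\frac12\log\frac{|y-(0,1)|+1-z}2=q(y)+\frac12\log\frac{|y|-z}2 .
\end{align*}
We have $p=O(|y|)$ near the origin, and $q=O(1/|y|)$ near infinity. Define
\begin{gather*}
  u_i(y)=\e_i\,p(y/z_i)+\sigma\e_i\,p(\check y/z_i)
         +\tfrac12x_i(\e_i+\sigma\e_i),\\
  U_x=a_0\log\rho+\sum_{i\geq1}u_i .
\end{gather*}
The components of $U_x$ are harmonic and add up to $\log\rho$. Hence
$W_x=\diag(e^{2U_x})$ is a solution, and
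$W_x(\check y)=\sigma W_x(y)\sigma$. Using the second expression for $p$ in
the terms $i<j$, we get for each $j\geq1$:
\begin{multline}\label{eq:regroup}
  U_x=c_j+\tfrac12a_{j-1}\log(|y|-z)+\tfrac12\sigma a_{j-1}\log(|y|+z)\\
  +\sum_{i<j}\bigl(\e_i\,q(y/z_i)+\sigma\e_i\,q(\check y/z_i)\bigr)
  +\sum_{i\geq j}u_i,
\end{multline}
where the vector $c_j$ depends on neither $x$ nor $y$.
\end{ex}

From now on, constants may depend on $k$, $A$ and $B$, but not on $j$ or $x$,
and $\asymp$ means that the ratio is bounded above and below by such
constants. Divide $\overline\Pi$ into the shells
\[
  S_1=\{|y|\leq\bar z_2/2\},\qquad
  S_j=\{\bar z_j/2\leq|y|\leq\bar z_{j+1}/2\},\quad j\geq2 .
\]
In the coordinates $y/\bar z_j$, the shell $S_j$ has one of three shapes, and
its corners are at $\pm e^{x_j}$. We can therefore cover it by the half-size
versions of a bounded number of charts of radius at most $1/100$, centered in
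$S_j$ and taken from a compact family. We call these the {\em standard
charts} of $S_j$, and we always use the rescaled coordinates in them. Let
\[
  \Xi_j=\diag\bigl(e^{U_0(\bar z_j,0)}\bigr).
\]
In a standard chart of $S_j$, the terms $i\neq j$ in~\eqref{eq:regroup} have
a uniformly bounded sum, and the remaining terms are explicit. It follows
that $W_x$ has the rod structure $(I_j,a_j)$, and that {\em $W_x$ is
$C$-bounded in the standard charts of $S_j$ with respect to the basis
$\Xi_j^{-1}e_b$}, suitably ordered, with $C$ independent of $j$ and $x$.

Let $\beta_j(x)$ be the defect of $W_x$ at $z_j$. Let $\nu_0$ and
$L_j=L_{-j}$ be the function $\nu$ and the constants $\ell_j$ of $W_0$,
normalized by $L_0=1$. Thus $\beta_j(0)=\log(L_{j-1}/L_j)$. Finally, put
$s(\rho)=\rho\,e^{\nu_0(\rho,0)}$ and $s_j=s(\bar z_j)$.

\begin{lemma}\label{lemma:defect}
For all $x\in\K$ and $j\geq1$, we have
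$|\beta_j(x)-\beta_j(0)-d_jx_j|\leq\frac14 10^{-j}$.
\end{lemma}

\begin{proof}
By~\eqref{eq:defect}, $\beta_j(x)$ is the limit of
$\e_j\cdot U_x+\log(r_2/r_1)$ as $y\to(0,z_j)$. In this limit
$|y|-z\sim r_1^2r_2^2/(2z_j)$, $|y|+z\to2z_j$, and
$p(\check y/z_j)\to\frac12\log2$, while
$p(y/z_j)+x_j/2=\log r_1-\frac12\log(2\bar z_j)$. Substituting
in~\eqref{eq:regroup}, we obtain:
\[
  \beta_j(x)=c_j'+\tfrac12\e_j\cdot(\sigma a_j-a_{j-1})\,x_j
  +\tfrac12\sum_{i>j}\e_j\cdot(\e_i+\sigma\e_i)\,x_i+\sum_{i\neq j}f_{ij}.
\]
Here $c_j'$ is independent of $x$, and $f_{ij}$ is a combination of
$\frac12\log(1+w)$ and $\frac12\log(1-w)$, where
$w=\min(z_i/z_j,z_j/z_i)$, with constant coefficients of absolute value at
most $2$. The coefficient of $x_j$ is $d_j$. The first sum is at most
$\frac29 10^{-j}$ in absolute value. If $|i-j|=l$, then $w\leq10^{-4l}$, and
$\log w$ differs from its value at $x=0$ by at most $2\cdot10^{l-j}$. Hence
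the second sum differs from its value at $x=0$ by at most
$16\sum_{l\geq1}10^{-3l-j}$. Since $\frac29+\frac{16}{999}<\frac14$, the
lemma follows.
\end{proof}

\begin{lemma}\label{lemma:growth}
For each $\kappa\in(1/2,1)$, one can choose $A$ and $B$ so that
\begin{equation}\label{eq:growth}
  s_j\asymp\bar z_j^{\,\kappa},\qquad |\Xi_j|\leq C\,100^{-j}s_j,\qquad
  L_i\,|\Xi_ja_i|\asymp s_j\quad\text{for }\bigl||i|-j\bigr|\leq1 .
\end{equation}
Moreover, $L_j\leq K^j$ for some $K\geq2$ and all $j\geq0$.
\end{lemma}

\begin{proof}
Let $t=\log\rho$ and $R_i=(\rho^2+\bar z_i^2)^{1/2}$. On $\{z=0\}$, we have
for any $j\geq1$:
\begin{equation}\label{eq:profile}
\begin{aligned}
  \rho\,\D_\rho U_0&=\tfrac12(a_j+\sigma a_j)
   +\tfrac12\sum_i(\e_i+\sigma\e_i)\bigl(1_{i>j}-\bar z_i/R_i\bigr),\\
  \rho\,\D_zU_0&=\tfrac12(\sigma a_j-a_j)
   +\tfrac12\sum_i(\e_i-\sigma\e_i)\bigl(1_{i\leq j}-\rho/R_i\bigr).
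\end{aligned}
\end{equation}
For $\bar z_j\leq\rho\leq\bar z_{j+1}$, both sums are bounded by an absolute
constant times $E=\bar z_j/\rho+\rho/\bar z_{j+1}$, and $\int E\,dt\leq2$
over this interval. There, by~\eqref{eq:nu},
\[
  \frac{d\log s}{dt}
  =\tfrac12\bigl(1+|\rho\,\D_\rho U_0|^2-|\rho\,\D_zU_0|^2\bigr)=d_j+O(E).
\]
Replacing $t$ by $t+A+B$ and $j$ by $j+2$ in~\eqref{eq:profile} permutes
$e_3,\dots,e_k$, and adds two terms of size $O(e^{-t})$ to each sum. Hence
$d\log s/dt$ differs by $O(e^{-t})$ from a function of period $A+B$, which
depends continuously on $(A,B)$. If $\kappa(A,B)$ is the mean of that
function, then $s\asymp\rho^{\kappa(A,B)}$ for $\rho\geq1$, and
\[
  \bigl|(A+B)\,\kappa(A,B)-(A/2+B)\bigr|\leq C_0,
\]
with $C_0$ an absolute constant.

Up to $O(E)$, the $t$-derivative of $\log s-U_0\cdot e_b$ is nonnegative; it
equals $1$ if $j$ is even and $b\leq2$, and $1/2$ if $j$ is odd and $b\geq3$.
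Thus $\log s-U_0\cdot e_b$ increases by at least $\min(A/2,B)-C_0$ between
$\bar z_j$ and $\bar z_{j+2}$, after enlarging $C_0$. This proves the second
estimate in~\eqref{eq:growth} whenever $A$ and $B$ exceed an absolute
constant. On this connected set of parameters, $\kappa(A,B)$ is continuous,
tends to $1/2$ as $A\to\infty$ with $B$ fixed, and tends to $1$ as
$B\to\infty$ with $A$ fixed. It therefore takes the value $\kappa$.

By Lemma~\ref{lemma:reg}, applied to $W_0$, we have $e^\mu\asymp s_j$
throughout $S_j$ in the standard charts. The third estimate follows for
$|i|=j-1$ and $|i|=j$ from the definition of $L_i$. Since the
expressions~\eqref{eq:profile} are bounded, $s_{j+1}\asymp s_j$, and the
entries of $\Xi_{j+1}$ and $\Xi_j$ are comparable. This gives the case
$|i|=j+1$, and also $L_j\leq K^j$.
\end{proof}

\section{Results and Proofs}\label{sec:results}

If $Y$ is a metric space and $t>0$, let $tY$ denote $Y$ with its distance
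multiplied by $t$.

\begin{mainthm}
Let $n\geq5$ and $3<\alpha<4$. There is a complete, simply connected,
Ricci-flat $n$-manifold $(M,g)$ with the following properties.
\begin{itemize}
\item[(i)] $|\nabla^l\Rm|\leq C_l(1+r)^{-2-l}$ for every $l\geq0$.
\item[(ii)] $b_2(M)=\infty$.
\item[(iii)] $C^{-1}R^\alpha\leq\Vol\{r\leq R\}\leq CR^\alpha$ for all
$R\geq1$.
\item[(iv)] The asymptotic cones of $M$ are the rescalings $tY$, $t>0$, of a
single two-dimensional space $Y$. Two of them, $tY$ and $t'Y$, are isometric
exactly when $t/t'$ lies in a certain infinite cyclic subgroup of
$(0,\infty)$. In particular, none of them is a metric cone.
\end{itemize}
\end{mainthm}

Summing (i) and (iii) over dyadic annuli shows that the usual integral
conditions on the curvature do not restore finiteness or uniqueness.

\begin{cor}
In each dimension $n\geq5$, there is a complete Ricci-flat manifold which
satisfies~\eqref{eq:decay} and $\int|\Rm|^p<\infty$ for all $p\geq2$, and
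which has infinite topological type and uncountably many asymptotic cones.
\end{cor}

\noindent{\em Proof of the Main Theorem.}
Fix $A$ and $B$ by Lemma~\ref{lemma:growth}, with $\kappa=1/(\alpha-2)$. Let
$N$ be a large integer, and put
\[
  \delta_j=N^{-1/2}10^{-j}.
\]
Until the end of Step 3, all constants are independent of $N$. There are four
steps.
\begin{description}
\item[Step 1] We round the vectors $NL_ja_j$ to admissible vectors $v_j$, and
deform $W_x$ to a map with rod structure $(I_j,v_j)$ and small tension.
\item[Step 2] We find a solution $G_x$ whose distance from this map is
$O(\delta_j)$ on $S_j$.
\item[Step 3] We find $x\in\K$ for which $G_x$ solves the Reduced Problem.
\item[Step 4] We determine the geometry of the resulting manifold at
infinity.
\end{description}

\step{1}
The rounding rests on an elementary sieve.

\begin{lemma}\label{lemma:lattice}
Let $k\geq3$ and $0<\gamma\leq1$. There is a constant $C$ with the following
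property. If $v\in\Z^k$ is primitive, $w\in\R^k$, and $|v|,|w|\leq R$, then
there is $u\in\Z^k$ such that $|u-w|\leq CR^\gamma$ and the pair $v,u$ is
part of a basis of $\Z^k$.
\end{lemma}

\begin{proof}
Let $h$ be a nonzero integer with $l$ distinct prime factors, and exclude at
most one residue class modulo each of them. By inclusion and exclusion, at
least $2^{-l}L-2^l$ among any $L$ consecutive integers remain. Since
$4^l\leq C|h|^{\gamma/2}$, every interval of length $C|h|^{\gamma/2}$, with a
larger $C$, contains two of the remaining integers.

We denote coordinates by superscripts. We must arrange that no prime divides
all the minors $v^bu^c-v^cu^b$. After permuting the coordinates, we may
assume $v^2\neq0$. For $b\neq1,3$, let $u^b$ be an integer nearest to $w^b$.
Choose $u^1$ within $CR^\gamma$ of $w^1$, prime to $v^2$, and such that
$h=v^1u^2-v^2u^1\neq0$. This is possible since there are two candidates, and
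we have $|h|\leq CR^2$. For each prime factor of $h$ which does not divide
both $v^1$ and $v^2$, pick $b\in\{1,2\}$ such that it does not divide $v^b$,
and exclude the residue class of $u^3$ for which it divides $v^bu^3-v^3u^b$.
Choose $u^3$ within $CR^\gamma$ of $w^3$ outside the excluded classes.

A prime which divides all the minors must now divide both $v^1$ and $v^2$. It
then does not divide $u^1$, and, since $v$ is primitive, it does not divide
some $v^c$. Hence it does not divide $v^1u^c-v^cu^1$, a contradiction.
\end{proof}

Choose $\gamma\leq1/2$ with $K^\gamma\leq10$. Let $v_0=e_1+e_2+Ne_3$, which
is primitive and fixed by $\sigma$. For $j\geq1$, obtain $v_j$ from
Lemma~\ref{lemma:lattice} with $v=v_{j-1}$, $w=NL_ja_j$ and $R=2NK^j$. For
large $N$ we have $CR^\gamma\leq R/2$, so $|v_j|\leq R$, and the induction
continues. Put $v_{-j}=\sigma v_j$ and $\hat v_j=v_j/(NL_j)$. Then
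\begin{equation}\label{eq:round}
  |v_j-NL_ja_j|\leq CN^{1/2}10^{|j|}.
\end{equation}
For fixed $j$, we have $\hat v_j\to a_j$ as $N\to\infty$. Hence the $v_j$ span
$\R^k$ when $N$ is large, and the rod structure $(I_j,v_j)$ is admissible.

Choose smooth axially symmetric cut-off functions $\chi_j$ on $\R^3$ as
follows. The function $\chi_0$ is even in $z$, equals $1$ for $|y|\leq2$, and
vanishes for $|y|\geq4$. For $j\geq1$, the function $\chi_j$ equals $1$ on
$\{\bar z_j/2\leq z\leq2\bar z_{j+1},\ \rho\leq z\}$, it is supported in
$\{\bar z_j/4\leq z\leq4\bar z_{j+1},\ \rho\leq2z\}$, and
$\chi_{-j}(y)=\chi_j(\check y)$. We also require
$|\nabla^l\chi_j|\leq C_l(1+|y|)^{-l}$. Define
\[
  T=1+\sum_{j\in\Z}\chi_j\,(\hat v_j-a_j)\,a_j^t .
\]
The supports of $\chi_i$ and $\chi_j$ are disjoint if $|i-j|\geq2$, and
$a_{j\pm1}\cdot a_j=0$. Hence $Ta_j=\hat v_j$ on every standard chart which
meets $I_j$, and $T$ is constant on those of type 2. By~\eqref{eq:growth}
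and~\eqref{eq:round}, we have in the standard charts of $S_j$:
\begin{equation}\label{eq:tilt}
  \Xi_jT\,\Xi_j^{-1}=1+O(\delta_j),
\end{equation}
with all derivatives in the rescaled coordinates of $\R^3$. For large $N$, we
may therefore put
\[
  \Gt_x=(\det T)^{2/k}\,(T^{-1})^t\,W_x\,T^{-1},\qquad
  \pt_x=\rho^{-2/k}\Gt_x .
\]
Then $\det\Gt_x=\rho^2$, and $\Gt_x(\check y)=\sigma\Gt_x(y)\sigma$.

In a standard chart of $S_j$ with center $y_0$, we call
$T(y_0)\Xi_j^{-1}e_b$ the {\em standard basis}. Suitably ordered, it is
adapted to the new rod structure. In this basis, $\Gt_x$ has the matrix
\[
  (\det T)^{2/k}\,V^t\bigl(\Xi_j^{-1}W_x\Xi_j^{-1}\bigr)V,\qquad
  V=\Xi_jT^{-1}T(y_0)\Xi_j^{-1}=1+O(\delta_j).
\]
If $m=2$, then $V=1$. If $m=1$, then $V$ fixes the first basis vector, so no
entry of $PVP^{-1}$ contains a negative power of $\zeta_1$. In all cases,
$PVP^{-1}=1+O(\delta_j)$ with all derivatives in $\zeta$. Consequently, the
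Hermitian matrices $H$ attached to $\Gt_x$ and to $W_x$, as in the proof of
Lemma~\ref{lemma:reg}, differ by $O(\delta_j)$ in $C^0$ on the chart, and in
$C^2$ on the half-size chart. It follows that $\Gt_x$ is $C$-bounded in the
standard basis. Its tension vanishes in the charts of type 2. In the other
charts, the left side of~\eqref{eq:gauge} is $\frac14\operatorname{div}J$, and
we conclude, after undoing the rescaling, that
\begin{equation}\label{eq:tension}
  |\tau(\pt_x)|\leq C\,\delta_j\,\bar z_j^{\,-2}\qquad\text{on }S_j .
\end{equation}

\step{2}
This step is the argument of~\cite{weinstein}, in the following form.

\begin{prop}\label{prop:exist}
Let $\pt\colon\R^3\sm\A\to\X$ be smooth. Suppose that $\psi\geq0$ is a $C^2$
function on $\R^3$ which tends to zero at infinity, and that
$|\tau(\pt)|\leq-\Delta\psi$. Then there is exactly one harmonic map
$\p\colon\R^3\sm\A\to\X$ with $\dist(\p,\pt)\leq\psi$.
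\end{prop}

\begin{proof}
Since the distance of $\X$ is convex, any two smooth maps satisfy
\begin{equation}\label{eq:subharmonic}
  \Delta\dist(\p_1,\p_2)\geq-|\tau(\p_1)|-|\tau(\p_2)|
\end{equation}
wherever they differ, see~\cite{schoen:yau} and~\cite[Lemma~1]{weinstein}.
Exhaust $\R^3\sm\A$ by smooth relatively compact domains $\Omega_i$. By
Hamilton's solution of the Dirichlet problem for nonpositively curved
targets~\cite{hamilton}, there is a harmonic map $\p_i$ on $\Omega_i$ equal
to $\pt$ on $\D\Omega_i$. The function $\dist(\p_i,\pt)-\psi$ is subharmonic
where it is positive, and is nonpositive on $\D\Omega_i$. Hence
$\dist(\p_i,\pt)\leq\psi$. Harmonic maps into a bounded subset of $\X$
satisfy an interior gradient estimate~\cite{cheng}, so a subsequence
converges smoothly on compact sets to the required map.

By~\eqref{eq:subharmonic}, the distance between two such maps is a bounded
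subharmonic function on $\R^3\sm\A$. Since $\A$ is polar, this function
extends subharmonically to $\R^3$. It tends to zero at infinity, and so it
vanishes.
\end{proof}

Let $\psi$ be the Newtonian potential of
$C\sum_i\delta_i\bar z_i^{\,-2}\chi_0(y/\bar z_{i+1})$, where we take
$\chi_0\geq0$. By~\eqref{eq:tension}, we have $|\tau(\pt_x)|\leq-\Delta\psi$
for every $x\in\K$. In the standard charts of $S_j$,
\begin{equation}\label{eq:psi}
  \psi\leq C\sum_i\delta_i\min\bigl(1,\bar z_i/|y|\bigr)
  \leq C\sum_{i\geq j}\delta_i+C\sum_{i<j}\delta_i10^{-4(j-i)}
  \leq C\delta_j .
\end{equation}
Let $\p_x=\rho^{-2/k}G_x$ be the harmonic map given by
Proposition~\ref{prop:exist}. By uniqueness, it is axially symmetric, and
$G_x(\check y)=\sigma G_x(y)\sigma$. By~\eqref{eq:compare}
and~\eqref{eq:psi}, we have in the standard charts of $S_j$:
\begin{equation}\label{eq:close}
  e^{-C\delta_j}\Gt_x\leq G_x\leq e^{C\delta_j}\Gt_x .
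\end{equation}
Thus $G_x$ is a solution with rod structure $(I_j,v_j)$. It is $C$-bounded in
all standard charts and bases, so the estimates of Lemma~\ref{lemma:reg} hold
uniformly in $j$ and $x$.

\step{3}
Let $\eta_j(x)$ be the defect of $G_x$ at $z_j$. It is a continuous function
on $\K$. Indeed, suppose that $x^{(i)}\to x$. Then $\pt_{x^{(i)}}\to\pt_x$
locally uniformly off the axis, and every subsequence of the maps
$\p_{x^{(i)}}$ has a further subsequence converging to a harmonic map within
distance $\psi$ of $\pt_x$. By uniqueness, the limit is $\p_x$. In the
coordinates $(r_1,r_2)$ centered at the corner $z_j$, the matrices $F$ are
equicontinuous by Lemma~\ref{lemma:reg}. Hence their values at the corner
converge too, and these determine the defect.

Near the corner $z_j$, we have $T^{-1}v_i=NL_ia_i$ for $i=j-1,j$. For
$\Gt_x$, the right side of~\eqref{eq:defect} is therefore
\[
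  \log(L_j/L_{j-1})+\beta_j(x)=\beta_j(x)-\beta_j(0).
\]
From~\eqref{eq:close} and Lemma~\ref{lemma:defect}, we obtain:
\[
  |\eta_j(x)-d_jx_j|\leq\bigl(\tfrac14+CN^{-1/2}\bigr)10^{-j}.
\]
Now fix $N$ so large that $CN^{-1/2}\leq1/4$. Since $d_j\geq1/2$, the map
\[
  x\longmapsto\bigl(x_j-\eta_j(x)/d_j\bigr)_{j\geq1}
\]
takes $\K$ into itself. It is continuous, because convergence in $\K$ is the
same as convergence of each coordinate. By Schauder's theorem, it has a fixed
point $x$, and then $\eta_j(x)=0$ for all $j\geq1$. The reflection symmetry
gives $\ell_{-j}=\ell_j$, so the defects at the corners $-z_j$ vanish as
well. Thus $G=G_x$ solves the Reduced Problem. Theorem~\ref{thm:manifold}
provides a simply connected Ricci-flat manifold $(M,g)$ which satisfies (ii).

\step{4}
Constants may now depend on $N$. Consider a standard chart of $S_j$. If it
meets the rod $I_i$, then $v_i$ is the corresponding element of the standard
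basis multiplied by $NL_i|\Xi_ja_i|\asymp s_j$. Form the basis which consists
of these rod vectors, and of $s_j$ times the other elements of the standard
basis. In this basis, $s_j^{-2}G$ is $C$-bounded. Since $\ell_i=1$, we have
$e^\mu\asymp s_j$ along the rods. Since $d\mu$ is bounded, the same holds on
all of $S_j$.

The new basis need not lie in $\Gamma$. However, its first $m$ elements are
the rod vectors, so it defines a local diffeomorphism from an open subset of
$\C^m\times\R^{2-m}\times\R^{k-m}$ onto the part of $M$ over the chart. The
formulas in the proof of Theorem~\ref{thm:manifold} hold in these
coordinates. With Lemma~\ref{lemma:reg}, they show that $s_j^{-2}g$, its
inverse, and all their derivatives are bounded uniformly in $j$. Hence, on
the preimage $M_j$ of $S_j$,
\begin{equation}\label{eq:curv}
  |\nabla^l\Rm|\leq C_l\,s_j^{-2-l}.
\end{equation}

In the quotient metric $e^{2\nu}(d\rho^2+dz^2)$, the diameter of $S_j$ is
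comparable to $s_j$, and for $j\geq2$ so is the distance between its two
boundary arcs. Moreover, $G\leq C\,\Xi_j^2$ on $S_j$. By~\eqref{eq:growth},
the torus orbits in $M_j$ thus have diameter at most $C\,100^{-j}s_j$. As
$s_j\asymp\bar z_j^{\,\kappa}$ grows geometrically, we conclude that $M$ is
complete, and that $r\asymp s_j$ on $M_j$ for large $j$. Now~\eqref{eq:curv}
gives (i). Furthermore,
\[
  \Vol M_j\asymp\int_{S_j}\rho\,e^{2\nu}\,d\rho\,dz\asymp\bar z_js_j^2
  \asymp s_j^{2+1/\kappa}=s_j^\alpha,
\]
and summing over $j$ gives (iii).

It remains to prove (iv). The orbits have diameter $o(r)$, so $M$ has the
same asymptotic cones as its quotient $\overline\Pi$. Let $j\to\infty$
through the multiples of $2(k-2)$. Since $x_i\to0$,
formula~\eqref{eq:regroup} shows that $U_x(\bar z_jy)-U_0(\bar z_j,0)$
converges on $\Pi$ to a limit $U_\infty$. It also shows that
$U_\infty(e^{A+B}y)$ differs from $U_\infty(y)$ by a permutation of the
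components and an additive constant. By~\eqref{eq:tilt}, \eqref{eq:close} and
Lemma~\ref{lemma:reg}, the matrices $\Xi_j^{-1}G(\bar z_jy)\Xi_j^{-1}$
converge smoothly on $\Pi$ to $\diag(e^{2U_\infty})$.

Let $h=e^{2\nu_\infty}(d\rho^2+dz^2)$ be a quotient metric of this limiting
solution. By~\eqref{eq:nu}, the dilation $y\mapsto e^{A+B}y$ preserves
$d\nu_\infty$, so it multiplies $h$-lengths by a constant $\lambda$. The
estimates above give $\lambda=e^{\kappa(A+B)}>1$. The completion $Y$ of
$(\overline\Pi\sm\{0\},h)$ is thus obtained by adding one point $o$. Along a
subsequence of any sequence of our indices $j$, the quotient metrics of
$s_j^{-2}g$, written in the coordinates $y/\bar z_j$, converge to a constant
multiple of $h$. The convergence is uniform in each standard chart, and the
union of the shells $S_i$ with $i\leq j-l$ has a rescaled diameter which
tends to zero as $l\to\infty$, uniformly in $j$. Hence the convergence holds
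in the pointed Gromov--Hausdorff sense. Since $s_{j+1}\asymp s_j$, every
asymptotic cone of $M$ is one of the spaces $tY$. All $t>0$ occur, because a
rescaling of an asymptotic cone is again an asymptotic cone.

By Lemma~\ref{lemma:reg}, $Y\sm\{o\}$ is a smooth Riemannian surface with
boundary and with right-angled corners. The corners form four orbits of the
dilation, and they accumulate only at $o$. An isometry from $Y$ to $tY$ must
therefore fix $o$ and permute the corners. The distances from $o$ to the
corners form a finite union of geometric progressions of ratio $\lambda$, and
multiplication by $t$ must preserve this set. Thus the numbers $t$ for which
$tY$ is isometric to $Y$ form a discrete subgroup of $(0,\infty)$. It
contains $\lambda$, and so it is infinite cyclic. Since a metric cone is
isometric to all of its rescalings, no $tY$ is a metric cone.
\qed

\end{document}
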